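\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{conjecture}[definition]{Conjecture}
\theoremstyle{remark}
\newtheorem{example}[definition]{Example}

\DeclareMathOperator{\vdim}{vdim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\FF{\mathbb{F}}
\def\sys{\mathcal{L}}
\def\OO{\mathcal{O}}
\def\ba{\mathbf{a}}
\def\bb{\mathbf{b}}
\def\eps{\varepsilon}

\begin{document}

\title{Homogeneous linear systems with twelve base points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that twelve general points of any equal multiplicity impose the expected number of conditions on plane curves of any degree, as predicted by the Segre--Harbourne--Gimigliano--Hirschowitz Conjecture. We deduce this from a stronger result on the Hirzebruch surface $\FF_4$.
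\end{abstract}

\maketitle

\section{Homogeneous linear systems}

In this paper we settle Conjecture \ref{conj} below for twelve points, with no bound on the degree or on the multiplicity. We work over $\C$. The results concern generic ranks of matrices defined over $\Z$, so they hold over every algebraically closed field of characteristic $0$.

Let $\sys(d;m^{\times r})$ be the system of plane curves of degree $d$ with multiplicity at least $m$ at $r$ general points. Its \emph{virtual dimension} is
$$\vdim \sys(d;m^{\times r})=\binom{d+2}{2}-1-r\binom{m+1}{2}.$$
The system is \emph{non-special} if its dimension equals $\max\{\vdim,-1\}$. The same terminology applies to the system $\sys_n(a,b;m^{\times r})$ of curves of class $aF_n+bH_n$ on the Hirzebruch surface $\FF_n$, where $F_n$ is a fiber and $H_n$ is a section with $H_n^2=n$. For equal multiplicities and $r\ge9$, the Segre--Harbourne--Gimigliano--Hirschowitz Conjecture takes the following form.

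\begin{conjecture}\label{conj}
For $r\ge 9$ the system $\sys(d;m^{\times r})$ is non-special for all $d$ and $m$.
\end{conjecture}

This is known when $r$ is a square \cite{CMsq,Evain,Roe} and when $m\le 42$ \cite{Dumcut}. Laface \cite{Laf} formulated the analogous conjecture on Hirzebruch surfaces and proved it for equal multiplicities $m\le3$. Dumnicki \cite{Dum} reached $m\le 8$.

Nagata's Conjecture has recently been proved \cite{OAI} (see also \cite{Tev}), but it does not decide Conjecture \ref{conj}. For $r=12$ it shows that the system is empty if $d\le\sqrt{12}\,m$ and, by the Kawamata--Viehweg theorem, that it is non-special if $d+3>\sqrt{12}\,(m+1)$. The remaining interval contains an integer $d$ for a set of multiplicities of density $\sqrt{12}-3\approx0.46$, and for large $m$ it is in this interval that the virtual dimension changes sign.

\begin{theorem}\label{plane}
The system $\sys(d;m^{\times 12})$ is non-special for all $d\ge0$ and $m\ge1$.
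\end{theorem}

\begin{theorem}\label{cone}
The system $\sys_4(a,b;m^{\times 12})$ is non-special for $0\le a\le 3$ and all $b\ge0$, $m\ge1$.
\end{theorem}

We know of no published proof of Conjecture \ref{conj} for any non-square $r$. Our argument relies on numerical relations particular to $r=12$, and it does not prove the Conjecture in general. It uses neither Nagata's inequality nor computer calculations.

We specialize the points so that a section of $\FF_4$ splits off many times (Section \ref{secred}). The residual systems degenerate to systems whose base points lie on two infinitesimal arcs. These admit an infinite sequence of birational transformations (Section \ref{secarcs}), which gives enough control of their curves to prove a vanishing theorem (Section \ref{secvan}).

Bounding the multiplicity of a curve in a limit divisor by means of a balanced normal bundle is Petrakiev's method \cite{Pet}, developed into a reflection principle by Dionne and Roth \cite{DR}. They proposed to combine it with an infinite sequence of birational maps on a special configuration. Laface and Ugaglia \cite{LU} carried this out to compute a ten-point Seshadri constant on $\PP^1\times\PP^1$. We follow that general plan. To obtain exact dimensions we add a transversality lemma in the spirit of Ciliberto and Miranda \cite{CM}, and a theorem of Miyaoka and Sakai \cite{Sak90}.

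\section{From $\PP^2$ to the Hirzebruch surface $\FF_4$}

For $e\in\Z$ let
$$V_e=\langle x^iy^j : i,j\ge0,\ i+4j\le e\rangle\subset\C[x,y].$$
This is the space of sections of $\OO(e)$ on the cone $\PP(1,1,4)$, obtained from $\FF_4$ by contracting the negative section. If $e=a+4b$ with $0\le a\le3$ and $b\ge0$, it is also the space of sections of $aF_4+bH_4$. The smooth part of the cone is covered by the chart $(x,y)$ and the chart
$$\tilde x=1/x,\qquad \tilde y=y/x^4,$$
in which $F\in V_e$ is represented by $x^{-e}F$. M\"obius transformations of $x$ lift to automorphisms of the cone preserving the section $y=0$.

Let $\delta(e,m)$ be the dimension of the vector space of those $F\in V_e$ which have multiplicity at least $m$ at twelve general points, and put
$$\chi(e,m)=\dim V_e-6m(m+1).$$
Theorem \ref{cone} is equivalent to the inequality
\begin{equation}\label{goal}
\delta(e,m)\le\max\{\chi(e,m),0\}.
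\end{equation}

\begin{proposition}\label{toplane}
Theorem \ref{cone} implies Theorem \ref{plane}.
\end{proposition}

\begin{proof}
We use the classical degeneration of the plane to the cone over a conic. Put $y=t-x^2$. The polynomials of degree at most $d$ in $x,t$ have the basis $y^jx^it^l$, where $i\in\{0,1\}$ and $2j+i+l\le d$. After rescaling $y$ by $\eps\ne0$, this space has the basis $y^jx^i(x^2+\eps y)^l$. For $\eps=0$ we obtain the monomial basis of $V_{2d}$, and we conclude by semicontinuity.
\end{proof}

\begin{definition}
An \emph{arc of weight $\mu$} is a germ of a smooth curve on the smooth part of the cone, together with an integer $\mu\ge1$. If $(t,u)$ are local coordinates in which the curve is $u=0$, the \emph{valuation} of the arc is
$$v\Big(\sum g_{ij}t^iu^j\Big)=\min\{i+\mu j: g_{ij}\ne0\}.$$
\end{definition}

The valuation does not depend on the coordinates, and it depends on the curve only modulo $t^\mu$. For $\mu=1$ it is the multiplicity. Writing $k_+=\max\{k,0\}$, the ideal $\{v\ge\alpha\}$ has colength
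$$T_\mu(\alpha)=\sum_{j\ge0}(\alpha-\mu j)_+ .$$
We will need the following standard collision.

\begin{lemma}\label{collide}
Take $l$ arcs of weight $\mu$ along a curve $y=f(x)$, at distinct points, and impose $v\ge\alpha$ on each. When the points come together, the flat limit is the condition $v\ge l\alpha$ on one arc of weight $l\mu$. The polynomial $f$ may vary at the same time.
\end{lemma}

\begin{proof}
The ideal is generated by the polynomials $(y-f)^j\prod_i(x-x_i)^{(\alpha-\mu j)_+}$, $j\ge0$. Its quotient is free over the ring of parameters, and we may set all $x_i$ equal.
\end{proof}

\section{Systems with two arcs}\label{secarcs}

\begin{definition}
Let $\varphi=(s,y_0,\dots,y_5)\in\C^7$ and $Y(x)=\sum y_ix^i$. Let $v_\infty$ be the valuation of weight $6$ along $\tilde y=-s\tilde x^5$ (that is, $xy+s=0$) at $\tilde x=0$. Let $v_0$ be the valuation of weight $6$ along $y=Y(x)$ at $x=0$. For a triple of integers $M=(e;\alpha,\beta)$ put
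\begin{gather*}
H_\varphi(M)=\{F\in V_e: v_\infty(x^{-e}F)\ge\alpha,\ v_0(F)\ge\beta\},\\
\chi(M)=\dim V_e-T_6(\alpha)-T_6(\beta).
\end{gather*}
\end{definition}

\begin{definition}
We call $\varphi$ \emph{regular} if $s\ne0$, $y_0\ne0$ and $y_0^2\ne sy_1$. Then
$$\xi=x+\frac{s}{Y(x)}-\frac{s}{y_0}$$
is a local parameter at $x=0$. We expand $Y=\sum_{i\ge0} z_i\xi^i$ and define
$$\varphi'=(z_5,z_4,z_3,z_2,z_1,z_0,-s).$$
For $M=(e;\alpha,\beta)$ we define $M'=(5e-4\alpha;\ \beta,\ 6e-5\alpha)$.
\end{definition}

\begin{proposition}\label{step}
If $\varphi$ is regular then $\dim H_\varphi(M)\le\dim H_{\varphi'}(M')$ for every $M$.
\end{proposition}

\begin{proof}
Put $t=e-\alpha$ and $e'=e+4t=5e-4\alpha$, and consider the birational involution
$$x'=x+s/y,\qquad y'=-y.$$
Let $F\in V_e$ satisfy $v_\infty(x^{-e}F)\ge\alpha$. We claim that $y^tF$, written in $x',y'$, belongs to $V_{e'}$ and has valuation at least $e'+t=6e-5\alpha$ along $x'y'+s=0$ at infinity.

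Both assumptions on $F$ are homogeneous for the grading $\deg x=1$, $\deg y=-1$. So we may assume that $F=x^wG(xy)$, where $w\in\Z$ and $G$ is a polynomial. The assumptions then read
$$\ord_0G\ge -w,\qquad w+5\deg G\le e,\qquad e-w+\ord_{-s}G\ge\alpha .$$
Substituting, we get
$$y^tF=\pm\, x'^{\,w-t}G^*(x'y'),\qquad G^*(z)=z^{t-w}(z+s)^wG(-z-s).$$
Since $s\ne0$, we have $\ord_0G^*\ge(t-w)_+$ and $\ord_{-s}G^*\ge w_+$. Moreover $\deg G^*=\deg G+t$. These three facts give the claim.

Near $(0,y_0)$ the involution is an isomorphism and $y^t$ is a unit. Put $\xi=x'-s/y_0$. The arc at $x=0$ is mapped to the arc $y'=-\sum z_i\xi^i$ at $\xi=0$. The arc at infinity is $y'=-s/\xi+O(\xi^{-2})$, and the error term does not affect its valuation. Now apply the automorphism of the cone
$$x''=1/\xi,\qquad y''=y'/\xi^4+z_4+z_3x''+z_2x''^2+z_1x''^3+z_0x''^4 .$$
It takes the arc at $\xi=0$ to $y''=-z_5/x''+O(x''^{-2})$ at infinity, and the arc at infinity to $y''=z_4+z_3x''+\dots+z_0x''^4-sx''^5$ at $x''=0$. These are the arcs of $\varphi'$. We have constructed an injective linear map $H_\varphi(M)\to H_{\varphi'}(M')$.
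\end{proof}

From now on $\theta=2+\sqrt3$. Note that $3<\theta<4$ and $4-\theta=1/\theta$.

\begin{proposition}\label{orbit}
Let $y_1,y_2$ be algebraically independent over $\Q$, and let $\varphi=(1,1,y_1,y_2,0,0,0)$. Then $\varphi,\varphi',\varphi'',\dots$ are all regular.
\end{proposition}

\begin{proof}
All the iterates have entries in the field $\Q(y_1,y_2)$, which is generated by $y_1^2/y_2$ and $y_1/y_2$. Let $\nu$ be the monomial valuation, trivial on $\Q$, with values $1$ and $\theta$ on these two generators. Congruences will be taken modulo its maximal ideal.

The rescalings $(s,Y(x))\mapsto(\rho_1s,\rho_1\rho_2Y(\rho_2x))$ preserve regularity, and rescaling $\varphi$ only rescales $\varphi'$. Call a tuple \emph{steep} if, after rescaling,
$$s=1,\qquad Y(x)=1+\eta\,\omega(x/\lambda),\qquad \nu(\lambda)=\theta\,\nu(\eta)>0,$$
where the polynomial $\omega$ has $\nu$-integral coefficients, $\omega(0)=0$, and
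$$\omega\equiv X+X^2\qquad\text{or}\qquad \omega\equiv X+X^2+X^3+X^4+X^5 .$$
The initial tuple is steep, with $\eta=y_1^2/y_2$ and $\lambda=y_1/y_2$. A steep tuple is regular, because the linear coefficient of $Y$ has negative valuation. It remains to show that steepness passes from a tuple to its successor.

Put $x=\lambda X$ and $\xi=\eta\,\Xi$. Then
$$\Xi=\frac{\lambda}{\eta}X-\frac{\omega(X)}{1+\eta\,\omega(X)}\equiv-\omega(X).$$
Hence $X$ is a power series in $\Xi$ with integral coefficients. Modulo $\Xi^6$ its reduction is
$$-\Xi-\Xi^2-2\Xi^3-5\Xi^4-14\Xi^5\qquad\text{or}\qquad-\Xi-\Xi^2-\Xi^3-\Xi^4-\Xi^5 .$$
From
$$Y=\frac1{1+\xi-x}=\frac1{1+\xi}+\frac{\lambda X}{(1+\eta\Xi)(1+\eta\Xi-\lambda X)}$$
we obtain $z_i=(-1)^i+\lambda\eta^{-i}g_i$, where all $g_i$ are integral and $g_4,g_5$ are units. Therefore
$$z_i\equiv(-1)^i\ \ (i\le3),\qquad \nu(z_4)=(\theta-4)\nu(\eta),\qquad\nu(z_5)=(\theta-5)\nu(\eta).$$
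Rescale the successor by $\rho_1=1/z_5$ and $\rho_2=z_5/z_4$. It takes the required form with
$$\eta'=1/z_4,\qquad\lambda'=-z_4/z_5,\qquad \omega'=-z_3X+z_2X^2-z_1X^3+z_0X^4+X^5 .$$
Indeed, $\omega'\equiv X+\dots+X^5$, while $\nu(\eta')=\nu(\eta)/\theta$ and $\nu(\lambda')=\nu(\eta)$.
\end{proof}

We fix $\varphi$ as in Proposition \ref{orbit} and write $H(M)$ for $H_\varphi(M)$.

\begin{definition}
For $M=(e;\alpha,\beta)$ put
$$c=c(M)=3e-2\alpha-2\beta,\qquad \ba(M)=(a_0,a_1)=(\alpha+c,\beta+c).$$
For $\ba=(a_0,a_1)\in\mathbb R^2$ put
$$\ell(\ba)=\theta a_1-a_0,\qquad q(\ba)=4a_0a_1-a_0^2-a_1^2=\ell(\ba)\,(a_0-a_1/\theta).$$
The symmetric bilinear form of $q$ is
$$B(\ba,\bb)=a_0(2b_1-b_0)+a_1(2b_0-b_1).$$
\end{definition}

The vector $\ba(M)$ belongs to the lattice $\Lambda=\{\ba\in\Z^2:3\mid a_0+a_1\}$. On this lattice
\begin{equation}\label{pell}
q(\ba)=3(a_0^2-3u^2),\qquad u=(a_1-2a_0)/3\in\Z .
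\end{equation}
In particular, for $0\ne\ba\in\Lambda$ the number $q(\ba)$ is a multiple of $3$ different from $-3$, $0$ and $6$. The transformation $M\mapsto M'$ preserves $c$ and replaces $(a_0,a_1)$ by $(a_1,4a_1-a_0)$, so it also preserves $q$.

\begin{proposition}\label{effective}
If $H(M)\ne0$ then $\ell(\ba(M))\ge0$.
\end{proposition}

\begin{proof}
The $i$th transform of $M$ has vector $(a_i,a_{i+1})$, where
$$a_i=A\theta^i+A'\theta^{-i},\qquad A=\ell(\ba(M))/(\theta^2-1).$$
Its degree is $\frac23(a_i+a_{i+1})-c$. By Propositions \ref{step} and \ref{orbit} this degree is non-negative for every $i\ge0$. Hence $A\ge0$.
\end{proof}

\section{Non-speciality of systems with two arcs}\label{secvan}

We use Sakai's vanishing theorem \cite[Theorem 5.1]{Sak84} in its Serre dual form: if $P$ is a nef and big $\Q$-divisor on a normal complex projective surface, then $H^1(\OO(-\lceil P\rceil))=0$. The next lemma is a version of the Miyaoka--Sakai theorem (see \cite{Sak90}, and compare \cite{Eno}). We include a proof for convenience.

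\begin{lemma}\label{MS}
Let $N$ be a big Weil divisor on a normal $\Q$-factorial projective surface, with $N^2>0$ and $H^1(\OO(-N))\ne0$. Then there is an effective divisor $C\ne0$ such that $(N-C)\cdot C\le0$ and $N-2C$ lies in the open positive cone.
\end{lemma}

\begin{proof}
Let $N=P+Z$ be the Zariski decomposition, so that $\lceil P\rceil=N-\lfloor Z\rfloor$. By Sakai's theorem we can choose a minimal divisor $C$ with $0\le C\le\lfloor Z\rfloor$ and $H^1(\OO(C-N))=0$. By assumption $C\ne0$.

Let $C_i$ be a component of $C$. By minimality the sheaf $\OO(C-N)/\OO(C-C_i-N)$ has a non-zero section. This sheaf is torsion free on $C_i$, so a sufficiently divisible power of the section is a non-zero section of a line bundle $\OO(n(C-N))|_{C_i}$. Thus $(N-C)\cdot C_i\le0$, and hence $(N-C)\cdot C\le0$. Finally,
$$(N-2C)^2=N^2-4(N-C)\cdot C>0,\qquad (N-2C)\cdot P=P^2>0. \qedhere$$
\end{proof}

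Let $\pi:X\to\PP(1,1,4)$ be the weighted blow-up, with weights $(1,6)$, of the two arcs of $\varphi$. The surface $X$ has only quotient singularities. Its exceptional curves $E_\infty,E_0$ define the valuations $v_\infty,v_0$, and each has self-intersection $-1/6$ and discrepancy $6$. We identify $(e;\alpha,\beta)$ with the Weil divisor class $\pi^*\OO(e)-\alpha E_\infty-\beta E_0$. Every class is of this form, $H^0(X,\OO(M))=H(M)$, and $-K_X=(6;6,6)$. The intersection form is
\begin{equation}\label{form}
M_1\cdot M_2=\frac{e_1e_2}4-\frac{\alpha_1\alpha_2+\beta_1\beta_2}6=\frac{B(\ba(M_1),\ba(M_2))}{18}-\frac{c(M_1)c(M_2)}{12}.
\end{equation}

\begin{lemma}\label{positive}
Let $C\ne0$ be an effective divisor on $X$ and let $\bb=\ba(C)$. Then $\ell(\bb)>0$. Moreover, $B(\ba,\bb)>0$ for every $\ba$ with $\ell(\ba)\ge0$ and $a_0>a_1$.
\end{lemma}

\begin{proof}
We may assume that $C$ is prime. The strict transform $\Gamma$ of the section $y=1+y_1x+y_2x^2$ has class $(4;2,6)$.

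By Proposition \ref{effective} we have $\ell(\bb)\ge0$. Since $\theta$ is irrational, equality would give $\bb=0$. Then $C$ would have class $(e;e,e)$ with $e>0$, so $C\ne\Gamma$ and $C\cdot\Gamma=-e/3<0$, which is impossible.

The strict transform $\Phi$ of $\tilde x=0$ has class $(1;1,0)$. The divisor $Q=\Gamma+4\Phi$, of class $(8;6,6)$, is nef because $Q\cdot\Gamma=0$ and $Q\cdot\Phi=1$. Therefore $b_0+b_1=3\,Q\cdot C\ge0$. The last assertion now follows from the identity
$$(\theta-1)B(\ba,\bb)=\sqrt3\,(a_0-a_1)\,\ell(\bb)+\ell(\ba)(b_0+b_1). \qedhere$$
\end{proof}

\begin{proposition}\label{vanish}
Let $M=(e;\alpha,\beta)$ satisfy
$$2\mid\alpha,\qquad6\mid\beta,\qquad\alpha>\beta,\qquad0\le c(M)\le6 .$$
Then either $H(M)=0$ or $\dim H(M)=\chi(M)$.
\end{proposition}

\begin{proof}
Assume $H(M)\ne0$, and put $c=c(M)$ and $\ba=\ba(M)$. From $\ell(\ba)\ge0$ and $a_0>a_1$ we get $a_1>0$, $\ell(\ba)>0$ and $q(\ba)>0$. In particular $\beta=a_1-c>-6$, so $\alpha>\beta\ge0$.

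The hypotheses give $a_0\equiv-c$ and $a_1\equiv c\pmod6$. Hence $u\equiv c\pmod 2$ in \eqref{pell}. We obtain the following information, where $i,j$ denote integers:
$$
\begin{array}{c||l|l}
c&\text{form of }q(\ba)&\text{consequence}\\ \hline
0,\,6&36(3i^2-j^2)&q(\ba)\ge72\\
1,\,5&3(24i-2)&q(\ba)\ge66\\
2,\,4&12(3i+1)&q(\ba)=12\text{ or }q(\ba)\ge48\\
3&9(3i^2-j^2)&q(\ba)\ge18
\end{array}
$$
The divisor $N=M-K_X$ has $\ba(N)=\ba$ and $c(N)=c-6$, so
$$N^2=\frac{q(\ba)}{18}-\frac{(6-c)^2}{12}.$$
By the table, $N^2>0$ unless $c=2$ and $q(\ba)=12$.

{\bf Case $c=2$, $q(\ba)=12$.} The sequence $a_i$ from the proof of Proposition \ref{effective} consists of positive even numbers. Since $a_0>a_1$, it attains its minimum at some $i\ge1$. There $a_i\le a_{i+1}\le3a_i$, and so
$$12=3a_i^2-(a_{i+1}-2a_i)^2\ge2a_i^2 .$$
Thus $(a_i,a_{i+1})=(2,4)$. The $i$th transform of $M$ is $(2;0,2)$, whose only section up to a scalar is $x^2$. By Proposition \ref{step}, $\dim H(M)=1$. On the other hand $e$ is even, $\alpha\equiv2\pmod6$ and $M^2=1/3$, so
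$$\chi(M)=\frac{(e+2)(e+4)}8-\frac{(\alpha+2)(\alpha+4)}{12}-\frac{\beta(\beta+6)}{12}=\frac{M^2}2+\frac c4+\frac13=1 .$$

{\bf Case $N^2>0$.} It suffices to prove $H^1(\OO(M))=0$. Indeed, then $H^1(\pi_*\OO(M))=0$, which implies that the two arcs impose independent conditions on $V_e$.

Suppose that $H^1(\OO(M))\ne0$. By Serre duality $H^1(\OO(-N))\ne0$. The divisor $N$ is big, since $N^2>0$ and $N\cdot(1;0,0)>0$. Let $C$ be given by Lemma \ref{MS}, and put $\bb=\ba(C)$ and $t=B(\ba,\bb)$. By Lemma \ref{positive}, $\ell(\bb)>0$ and $t>0$.

We claim that $q(\bb)<t/2$. This is clear if $q(\bb)<0$. Otherwise $\bb$ lies in the component $\{q>0,\ \ell>0\}$ of $\{q>0\}$, which contains $\ba(Q)=(6,6)$. By \eqref{form}, $\ba-2\bb$ lies in the same component, because $(N-2C)^2>0$, $Q\cdot(N-2C)>0$ and $c(Q)=0$. Hence $B(\ba-2\bb,\bb)>0$, which is the claim.

Write $c'=c(C)$. Combining the claim with $(N-C)\cdot C\le0$ and \eqref{form}, we get
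\begin{equation}\label{small}
0<\frac t2<t-q(\bb)\le\frac32c'(c-6-c')\le\frac38(6-c)^2 .
\end{equation}
Since $\bb\in\Lambda$, the number $t$ is divisible by $3\gcd(a_0,a_1)$. Recall also that $q(\bb)\in3\Z\setminus\{-3,0,6\}$. Each value of $c$ now leads to a contradiction.
\begin{itemize}
\item If $c\ge4$ then \eqref{small} gives $t<3$, whereas $3\mid t$.
\item If $c=3$ then \eqref{small} gives $t<7$, whereas $9\mid t$.
\item If $c=2$ then $6\mid t$, so $t=6$ and $0\le q(\bb)<3$.
\item If $c=0$ then $18\mid t$, so $t=18$ and $4<q(\bb)<9$.
\item If $c=1$ then $a_0,a_1$ are odd, so $t\equiv b_0+b_1\equiv q(\bb)\pmod2$. Hence $t-q(\bb)=6$ and $t<12$, which leaves only $t=9$, $q(\bb)=3$. But $q$ has signature $(1,1)$, so $t^2\ge q(\ba)q(\bb)\ge198$. \qedhere
\end{itemize}
\end{proof}

\section{Reduction along a section}\label{secred}

We begin with a transversality statement in one variable.

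\begin{lemma}\label{transv}
Let $n\ge0$, $\sigma\in\{0,1,2\}$ and $\kappa=(3-\sigma)n$. Put $P_1=x-\gamma$, $P_2=x-\gamma-\eps$ and
$$S=\big\langle\, g\cdot(xP_1^3)^{n-i}P_2^{3i}\ :\ 0\le i\le n,\ g\in\C[x],\ \deg g\le\sigma\,\big\rangle .$$
Let $U$ be a fixed space of polynomials of degree at most $4n+\sigma$. Then for general $(\gamma,\eps)$ we have $\dim(U\cap S)\le(\dim U-\kappa)_+$.
\end{lemma}

\begin{proof}
We may assume $n\ge1$. Put $h=3n+\sigma$, so that $\kappa\le h$. There are $\kappa$ integers of the form $p=3b-j$ with $1\le b\le n$ and $0\le j\le2-\sigma$, and they lie between $1$ and $h$. For each of them define
$$L_p(f)=(\Res_{x=0}+\Res_{x=\gamma})\,\frac{f\,dx}{x^{n+1-b}P_1^{h+1-p}P_2^{p}} .$$
Let $f=g\cdot(xP_1^3)^{n-i}P_2^{3i}$ be a generator of $S$. If $i<b$, the form is regular at $0$ and at $\gamma$. If $i\ge b$, it is regular at $\gamma+\eps$. It is then also regular at infinity, since the coefficient of $dx$ has degree at most $b-i-2$. In both cases $L_p(f)=0$.

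Now fix $\gamma\ne0$ and let $\eps\to0$. The residue at $0$ stays bounded. We compute the residue at $\gamma$ by substituting $x=\gamma+\eps z$. For $0\le i<\kappa$ we have
$$\Res_{z=0}\,z^{i-h-1+p}(z-1)^{-p}\,dz=(-1)^p\binom{h-1-i}{p-1},$$
and therefore
$$\eps^hL_p\big((x-\gamma)^i\big)=
\begin{cases}
\eps^i\left((-1)^p\gamma^{b-n-1}\binom{h-1-i}{p-1}+O(\eps)\right)&\text{if } i<\kappa,\\
O(\eps^\kappa)&\text{if } i\ge\kappa .
\end{cases}$$

The $\kappa\times\kappa$ matrix of these binomial coefficients is invertible. Otherwise some non-zero combination of the polynomials $(1+t)^{h-1-i}$, $0\le i<\kappa$, would have at most $h-\kappa$ terms. It would also vanish to order at least $h-\kappa$ at $t=-1$, which is impossible by the Vandermonde determinant.

Write $f=\sum f_i(x-\gamma)^i$. For small $\eps\ne0$ we can solve the equations $L_p(f)=0$ for $\eps^if_i$, $i<\kappa$. They become
$$f_i=\sum_{l\ge\kappa}O(\eps)\,f_l,\qquad 0\le i<\kappa .$$
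If $\gamma$ is not a zero of the Wronskian of $U$, the functionals $f_0,\dots,f_{\kappa-1}$ have rank $\min\{\kappa,\dim U\}$ on $U$. For small $\eps$ the displayed equations have at least this rank, and they hold on $S$.
\end{proof}

\begin{definition}
A \emph{special configuration} consists of six points of the section $y=0$ and two arcs of weight $3$ transversal to this section, based at two further points of it. We require the arcs to lie on a curve $\tilde y=f(\tilde x)$. Given $e$ and $m$, let $H_j$ be the space of those $F\in V_e$ which are divisible by $y^j$, have multiplicity at least $m$ at the six points, and have valuation at least $3m$ on both arcs.
\end{definition}

\begin{proposition}\label{reduce}
Let $k=8m-e\ge1$. Write $k=4n+\sigma$ with $0\le\sigma\le3$, and put
$$h=3n+\sigma,\qquad\kappa=(3-\sigma)n .$$
For every special configuration we have
$$\delta(e,m)\le
\begin{cases}
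\dim H_m&\text{if } h>m,\\
\dim H_h&\text{if } h\le m,\ \sigma=3,\\
\max\{\dim H_h-\kappa,\ \dim H_{h+1}\}&\text{if } h\le m,\ \sigma\le2 .
\end{cases}$$
\end{proposition}

\begin{proof}
After a M\"obius transformation the arcs are based at $x=0$ and $x=\infty$, and the six points are $(x_i,0)$ with $x_i\ne0$. Put $\Pi=\prod_{i=1}^6(x-x_i)$. Let $A\subset V_e$ be the subspace defined by the conditions on the two arcs.

At $x=0$ we can compute the valuation in the coordinates $t=y$ and $u=x-g(y)$, where $g(0)=0$, and similarly at infinity. Hence, if $F=f(x)y^j+O(y^{j+1})$ belongs to $A$, then every monomial $x^i$ of $f$ satisfies
\begin{equation}\label{weights}
i+\frac j3\ge m,\qquad i+\frac{11j}3\le e-m .
\end{equation}

{\bf Step 1: the limit.} Choose constants $w_1,\dots,w_6$. Let $A_\tau\subset A\otimes\C[[\tau]]$ be the module of sections with multiplicity at least $m$ at the points $(x_i,\tau w_i)$. By Lemma \ref{collide} the condition on each arc is a limit of three $m$-fold points, so $A_\tau$ has rank at least $\delta(e,m)$. It is a saturated submodule, so its reduction $A_0\subset H_0$ modulo $\tau$ satisfies
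$$\dim A_0\ge\delta(e,m).$$

Let $W_l$ be the space of polynomials $G(x,w)$ of degree at most $l$ in $w$ which have multiplicity at least $m$ at all $(x_i,w_i)$, and all of whose monomials $x^iw^j$ satisfy \eqref{weights}. For $0\ne F=\sum\tau^iF_i\in A_\tau$ write
$$F(x,\tau w)=\tau^lG(x,w)+O(\tau^{l+1}),\qquad G\ne0 .$$
For $j\le l$ the polynomial $F_{l-j}\in A$ is divisible by $y^j$, and its coefficient of $y^j$ is the coefficient of $w^j$ in $G$. It follows that $G\in W_l$, that $F_0\in H_l$, and that the coefficient of $y^l$ in $F_0$ is the coefficient of $w^l$ in $G$.

{\bf Step 2: the choice of $w_i$.} Take $P_1,P_2$ as in Lemma \ref{transv}, with $(\gamma,\eps)$ general. Since $xP_1$ and $P_2$ are coprime, there are polynomials $R_1,R_2$ with
$$P_1R_2-P_2R_1=\Pi,\qquad \deg R_1\le1,\qquad \deg R_2=5,\qquad R_2(0)=0 .$$
Note that $R_1(0)\ne0$. Put
$$G_1=P_1w+R_1,\qquad G_2=P_2w+R_2,\qquad w_i=-R_1(x_i)/P_1(x_i).$$

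Choose $\psi\in\C[x]$ with $\psi(x_i)=w_i$. The polynomials of degree at most $1$ in $w$ vanishing at all $(x_i,w_i)$ form a $\C[x]$-module with basis $\Pi$, $w-\psi$. It contains $G_1$ and $G_2$, and comparing determinants shows that they are also a basis. A polynomial $\sum g_j(x)(w-\psi)^j$ has multiplicity at least $m$ at the six points if and only if $\Pi^{m-j}\mid g_j$ for $j\le m$. Consequently, for $l\le m$, every $G\in W_l$ is a linear combination of the products
$$\Pi^{m-l}\,x^i\,G_1^{\,l-j}G_2^{\,j},\qquad i\ge0,\quad0\le j\le l .$$

For the weights $(1,\frac13)$ of $(x,w)$, the lowest terms of $\Pi,G_1,G_2$ are multiples of $1,1,w$. For the weights $(1,\frac{11}3)$, their highest terms are $x^6,xw,x^5$. So the above products have pairwise distinct lowest monomials and pairwise distinct highest monomials. Therefore each product occurring in $G$ must itself satisfy \eqref{weights}, which means that
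\begin{equation}\label{strip}
0\le3(i-m)+j\le4l-3k .
\end{equation}
Since $4h-3k=\sigma\le3$, we get $W_l=0$ whenever $l\le m$ and $l<h$. By Step 1, $A_0\subset H_{\min\{h,m\}}$. This proves the first two cases.

{\bf Step 3: the coefficient of $y^h$.} Let $h\le m$ and $\sigma\le2$. For $F\in H_h$ the coefficient of $y^h$ is divisible by $\Pi^{m-h}$. By \eqref{weights} it has the form
$$\Pi^{m-h}x^{m-n}\tr(F),\qquad \tr(F)\in\C[x],\quad\deg\tr(F)\le k .$$
The linear map $\tr$ has kernel $H_{h+1}$, and its image $U$ does not depend on $(\gamma,\eps)$.

Let $F\in A_0$. By Step 1 and \eqref{strip} for $l=h$, with $i$ replaced by $m-i$, the polynomial $\tr(F)$ is a combination of the polynomials
$$x^{n-i}P_1^{h-j}P_2^{j},\qquad 0\le j\le h,\quad0\le j-3i\le\sigma .$$
Here necessarily $0\le i\le n$, so they belong to the space $S$ of Lemma \ref{transv}. Thus
$$\dim A_0\le\dim H_{h+1}+(\dim U-\kappa)_+=\max\{\dim H_h-\kappa,\ \dim H_{h+1}\}.\qedhere$$
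\end{proof}

\begin{proposition}\label{compare}
Put $M_j=(e-4j;\ 6m-2j,\ 6m-6j)$. There is a special configuration for which $\dim H_j\le\dim H(M_j)$ for $0\le j\le m+1$.
\end{proposition}

\begin{proof}
Division by $y^j$ identifies $H_j$ with the subspace of $V_{e-4j}$ defined by multiplicity at least $m-j$ at the six points and valuation at least $3m-j$ on both arcs.

Replace $y$ by $y-(1+y_1x+y_2x^2)$ in the definition of $H(M_j)$. The two arcs of $\varphi$ become
$$y=0\ \text{ at } x=0,\qquad \tilde y=-\tilde x^2(y_2+y_1\tilde x+\tilde x^2+\tilde x^3)\ \text{ at }\tilde x=0 .$$
For general $t$, the six points $(it,0)$, $1\le i\le6$, together with the arcs of weight $3$ along
$$\tilde y=-\tilde x(\tilde x-t)(y_2+y_1\tilde x+\tilde x^2+\tilde x^3)$$
at $\tilde x=0$ and $\tilde x=t$, form a special configuration. By Lemma \ref{collide}, as $t\to0$ the conditions above tend to $v_0\ge6(m-j)$ and $v_\infty\ge2(3m-j)$. The assertion follows by semicontinuity.
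\end{proof}

\section{Final computation}

\begin{proof}[Proof of Theorems \ref{plane} and \ref{cone}]
By Proposition \ref{toplane} it is enough to prove \eqref{goal}. First let $e<8m$. We use the notation of Proposition \ref{reduce} and the configuration of Proposition \ref{compare}. We have
$$c(M_j)=4j-3k,\qquad \ba(M_j)=(6m-3k+2j,\ 6m-3k-2j).$$

If $h>m$, then for $M_m$ we have $a_1=4m-3k<0$ and $a_0>a_1$, so $\ell(\ba(M_m))<0$. Proposition \ref{effective} gives $H(M_m)=0$, and hence $\delta(e,m)=0$.

Now let $h\le m$. If $H(M_h)=0$, then $H_{h+1}\subset H_h=0$ and again $\delta(e,m)=0$. So assume $H(M_h)\ne0$. In particular $e\ge4h$, and for $0\le j\le h$ we have
\begin{align*}
\chi(M_j)-\chi(M_{j+1})&=(e-4j+1)-2\big(m-\lfloor j/3\rfloor\big)-6(m-j)\\
&=2j+2\lfloor j/3\rfloor+1-k .
\end{align*}
The sum of these numbers over $0\le j<h$ equals
$$h(h-k)+3n(n-1)+2\sigma n=-\kappa .$$
Since $\chi(M_0)=\chi(e,m)$, $c(M_h)=\sigma$ and $h\ge1$, Proposition \ref{vanish} gives
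$$\dim H(M_h)=\chi(M_h)=\chi(e,m)+\kappa .$$
If $\sigma=3$ then $\kappa=0$, and \eqref{goal} follows from Proposition \ref{reduce}. If $\sigma\le2$ then $c(M_{h+1})=\sigma+4\le6$. By Proposition \ref{vanish}, the dimension of $H(M_{h+1})$ is either $0$ or
$$\chi(M_{h+1})=\chi(e,m)+\kappa-(k+1)<\chi(e,m).$$
Proposition \ref{reduce} again gives \eqref{goal}.

Finally let $e\ge8m$. For $m=1$ the inequality \eqref{goal} is clear, since general simple points impose conditions of maximal rank on any space of polynomials. For $m\ge2$ we have $\chi(8m-2,m)=2m(m-2)\ge0$. By the case already proved, the twelve points impose independent conditions on $V_{8m-2}$, and hence on $V_e\supset V_{8m-2}$.
\end{proof}

\begin{example}
The system $\sys(215;62^{\times12})$ is given by $23436$ equations in $23436$ unknowns. Its multiplicity exceeds $42$, and its degree lies in the interval left open by Nagata's inequality. Here $e=430$, $k=66$, $\sigma=2$, $h=50$ and $\kappa=16$. The transformations
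$$M_{51}=(226;270,66)\mapsto(50;66,6)\mapsto(-14;6,-30)$$
end in a negative degree, so $H(M_{51})=0$. For $M_{50}=(230;272,72)$ we have $\chi(M_{50})=16$, and Proposition \ref{vanish} gives $\dim H(M_{50})=16$. By Propositions \ref{reduce} and \ref{compare}, $\delta(430,62)\le\max\{16-16,0\}=0$. Thus the system is empty.
\end{example}

\end{document}
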